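\documentclass[a4paper,USenglish,cleveref,numberwithinsect,thm-restate]{lipics-v2021}
\usepackage{amsmath,amssymb,mathtools}
\nolinenumbers
\hideLIPIcs

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\widetilde{\mathcal{O}}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\bits}{\operatorname{bits}}
\newcommand{\eps}{\varepsilon}
\newtheorem{fact}[theorem]{Fact}
\crefname{fact}{Fact}{Facts}
\crefname{observation}{Observation}{Observations}

\title{Optimal Binary Search Trees via Core-Sparse Monge Matrices}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\subtitle{Subquadratic Algorithms and Matching Lower Bounds}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
An \emph{optimal binary search tree} minimizes the total cost of searches whose frequencies are known in advance.
Knuth [Acta Informatica, 1971] constructs such a tree on $n$ keys in $\Oh(n^2)$ time.
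Faster exact algorithms are known when all searches are unsuccessful, and when no frequency is far below the average; in the latter case, Larmore [J.~Algorithms, 1987] achieved $\Oh(n^{1.6})$ time.

We give a deterministic algorithm that, for arbitrary non-negative integer frequencies with sum $W$, constructs an optimal tree in $\tOh(\min\{n+W,\; nW^{1/3}\})$ time.
Hence, the best static tree for a given access sequence can be found in time near-linear in the input length, and Knuth's bound can be improved polynomially whenever $W\le n^{3-\Omega(1)}$.
For real probabilities that are all at least $1/\Phi$, we obtain $\tOh(n\sqrt{\Phi})$ time, which lowers Larmore's bound to $\tOh(n^{3/2})$.
The algorithms combine the core-sparse Monge matrix multiplication of Gawrychowski, Gorbachev, and Kociumaka [ESA 2025] with a new bound on the number of positions that heavy subtrees can take across all near-optimal trees.

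Both running times are conditionally tight wherever they are subquadratic.
A polynomial improvement for $W=n^{\gamma}$ or for $\Phi=n^{\gamma}$, with any single $\gamma>1$, would decide satisfiability of Boolean formulas with $N$ variables and size $2^{o(N)}$ in $2^{(1-\Omega(1))N}$ time.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the \emph{optimal binary search tree} problem, we are given weights $p_1,\ldots,p_n\ge 0$ of $n$ ordered \emph{keys} and weights $q_0,\ldots,q_n\ge 0$ of the $n+1$ \emph{gaps} around them.
The weights count successful and unsuccessful searches, respectively, and the task is to build a search tree that minimizes the total number of comparisons.
Dynamic programming solves the problem in cubic time~\cite{GM59}, and Knuth~\cite{Knu71} reduced this to $\Oh(n^2)$ in 1971.
Yao~\cite{Yao82} traced the speed-up to the \emph{Monge property} of the matrix that holds the costs of all subproblems.
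The quadratic bound is still the best one known in general; see~\cite{Nag97} for a survey.

Two special cases admit faster exact algorithms.
If all key weights are zero, the Hu--Tucker algorithm~\cite{HT71} takes $\Oh(n\log n)$ time.
If every weight is at least a constant fraction of the average, Larmore's algorithm~\cite{Lar87} takes $\Oh(n^{1.6})$ time.
Karpinski, Larmore, and Rytter~\cite{KLR96} parallelized the latter approach and applied it to randomly permuted weights.
The approach tabulates the costs of light subtrees and then sweeps over all possible node positions in the top levels of the tree.
Its exponent comes from the rate at which subtree weights decrease with depth: they may drop by only the golden ratio per level~\cite{HLM86}, whereas the number of positions doubles.

A separate line of work concerns Monge matrices with a small \emph{core}, that is, with few non-zero mixed second differences.
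Extending the results of Tiskin~\cite{Tis15} and Russo~\cite{Rus12}, Gawrychowski, Gorbachev, and Kociumaka~\cite{GGK25} showed how to compute the min-plus product of two $n\times n$ Monge matrices of core size $\delta$ in $\Oh(n+\delta\log\delta)$ time.
A central motivation was to move from unweighted to weighted problems.
Their algorithm has been used for edit distance with integer weights~\cite{GK25} and for cliques in circular-arc graphs~\cite{MPS26}, and their question on weighted increasing subsequences was answered by other means~\cite{Kor26}.
It is natural to ask whether sparse cores also help with Knuth's problem, and how large the weights can be before the advantage is lost.

\subparagraph{Our Results.}
We determine the complexity of the problem in terms of $n$ and the total weight $W\coloneqq\sum_k p_k+\sum_j q_j$, up to subpolynomial factors and subject to a hardness assumption for the lower bound.
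Our main result is the following algorithm.\footnote{The notation $\tOh(\cdot)$ hides factors polynomial in $\log n$. We use the word RAM for integer weights and the real RAM for real weights.}

\begin{restatable}{theorem}{thmmain}\label{thm:main}
There is a deterministic algorithm that, given non-negative integer weights with sum $W\ge 1$, constructs an optimal binary search tree in $\tOh(\min\{n+W,\; nW^{1/3}\})$ time.
\end{restatable}

When the weights are the counts in an access sequence, $W$ is the length of that sequence.
Thus, up to logarithmic factors, finding the best static tree takes no longer than reading the keys and the sequence.
To our knowledge, nothing better than Larmore's bound was known even for positive integer weights bounded by an arbitrary constant.
The new running time stays truly subquadratic for all $W\le n^{3-\Omega(1)}$, however the weight is distributed.

The method applies to real weights too.
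Define the \emph{spread} of an instance as $\Phi\coloneqq W/\min_{k}(q_{k-1}+p_k+q_k)$.
Larmore's condition implies $\Phi=\Oh(n)$, so the next theorem improves his bound to $\tOh(n^{3/2})$.

\begin{restatable}{theorem}{thmreal}\label{thm:real}
There is a deterministic algorithm that, given non-negative real weights of spread $\Phi$, constructs an optimal binary search tree in $\tOh(n\sqrt{\Phi})$ time.
\end{restatable}

The proofs rest on two structural results.
First, as in the parallel algorithms of Atallah et al.~\cite{AKLMT89}, we compute the cost matrix with one min-plus product per tree level.
In \cref{sec:core}, we choose the starting matrix so that every iterate is Monge and has core size near-linear in $n+W$.
Second, in \cref{sec:slots}, we show that the ancestors of a fixed leaf that weigh more than $\tau$ can take only $\tOh(W/\tau)$ positions per level, \emph{over all near-optimal trees together}.
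This removes the golden ratio from the analysis.
In \cref{sec:algorithm}, we find these positions by applying the first result to rounded weights, and we then run a sweep in the style of~\cite{Lar87,KLR96} on them alone.

\subparagraph{Optimality.}
Neither theorem can be improved polynomially at any point of its range unless satisfiability of general Boolean formulas admits an exponential speed-up.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
Suppose that, for some rational $\gamma>1$ and some $\eps>0$, the cost of an optimal binary search tree can be computed
\begin{enumerate}
\item in $\Oh(n^{\min\{\gamma,\,1+\gamma/3,\,2\}-\eps})$ time for integer weights with $W\le n^{\gamma}$, or
\item in $\Oh(n^{\min\{1+\gamma/2,\,2\}-\eps})$ time for $\Oh(\log n)$-bit integer weights with $\Phi\le n^{\gamma}$.
\end{enumerate}
Then satisfiability of Boolean formulas with $N$ variables and size $2^{o(N)}$ can be decided in $2^{(1-\Omega(1))N}$ time.
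\end{restatable}

Abboud, Hansen, Vassilevska Williams, and Williams~\cite{AHVW16} derive the same conclusion from a truly subquadratic algorithm for edit distance.
They show that it would imply that $\mathsf{E}^{\mathsf{NP}}$ has no formulas of size $2^{o(N)}$.
We do not use the Strong Exponential Time Hypothesis, which concerns $k$-CNF formulas only and has recently been reported to be false (see~\cite{Chu26}).
The reduction is outlined in \cref{sec:lower-sketch} and proved in \cref{app:lower}.

\subparagraph{Open Problem.}
Our algorithms cover the variant in which all searches are successful, that is, $q_0=\cdots=q_n=0$.
Our hard instances, however, put weight on both keys and gaps.
We leave open whether this variant is easier than the general problem.

\section{Preliminaries}\label{sec:prelim}

We write $[a\dd b]$, $[a\dd b)$, and $(a\dd b]$ for integer intervals.
Logarithms are binary, $n\ge1$, and $\lambda\coloneqq\lceil\log(n+1)\rceil$.

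Key $k$ lies between gaps $k-1$ and $k$; keys and gaps are jointly called \emph{items}.
For $0\le i\le j\le n$, the \emph{range} $(i,j)$ consists of gaps $i,\ldots,j$ and the keys between them.
Its total weight $w_{i,j}$ is a difference of two prefix sums, so it is a function of $i$ plus a function of $j$.

\begin{definition}
A \emph{tree} on a range is a full binary tree whose leaves are the gaps and whose internal nodes are the keys of the range, in symmetric order.
Its \emph{cost} is $\sum_k p_k(\operatorname{depth}(k)+1)+\sum_j q_j\operatorname{depth}(j)$, where the root has depth $0$.
The \emph{weight} of a node is the total weight of its subtree.
We denote the minimum cost of a tree on $(i,j)$ by $C_{i,j}$, and we set $\OPT\coloneqq C_{0,n}$.
\end{definition}

We have $C_{i,i}=0$ and, for $i<j$,
\begin{equation}\label{eq:rec}
C_{i,j}=w_{i,j}+\min_{k\in(i\dd j]}\left(C_{i,k-1}+C_{k,j}\right).
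\end{equation}
A balanced tree shows that $C_{i,j}\le\lambda w_{i,j}$.

\begin{fact}[\cite{Knu71,Yao82}]\label{fct:ky}
We have $C_{i,j}+C_{i',j'}\le C_{i,j'}+C_{i',j}$ for all $i\le i'\le j\le j'$.
For every $\ell\ge1$, the values $C_{i,j}$ with $j-i\le\ell$ can be computed in $\Oh(n\ell)$ time.
\end{fact}

We only need a weak form of the known bounds on subtree weights~\cite{HLM86}.

\begin{lemma}\label{lm:halving}
In an optimal tree of weight $w$, every internal node at depth $d$ has weight at most $2^{-\lfloor d/2\rfloor}w$.
\end{lemma}
\begin{proof}
Subtrees of optimal trees are optimal, so it is enough to consider an internal node $z$ at depth $2$.
A single or double rotation at the root lifts all items in the subtree of $z$ by at least one level, and it lowers every other item by at most one level.
The cost cannot decrease, so $z$ has weight at most $w/2$.
\end{proof}

\begin{observation}\label{obs:traceback}
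Given oracle access to $C$ on the subranges of a range with $m$ gaps, an optimal tree on that range can be built using $\Oh(m\log (m+1))$ time and oracle calls.
\end{observation}
\begin{proof}
Search for a minimizer in \eqref{eq:rec} alternately from both ends, and recurse.
The work at each node is proportional to the size of its smaller subtree.
\end{proof}

We follow the terminology of~\cite{GGK25} for matrices.

\begin{definition}
The \emph{density} of a matrix $A$ at $(i,j)$ is $A^{\square}_{i,j}\coloneqq A_{i,j+1}+A_{i+1,j}-A_{i,j}-A_{i+1,j+1}$, and $A$ is \emph{Monge} if no density is negative.
The \emph{core} of $A$ lists the non-zero densities with their positions, and $\delta(A)$ is their number.
The \emph{condensed representation} of $A$ comprises its core, its first row, and its first column.
The \emph{min-plus product} is given by $(A\otimes B)_{i,j}\coloneqq\min_k(A_{i,k}+B_{k,j})$.
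\end{definition}

\begin{fact}[{\cite[Theorem 1.2, Facts 2.4 and 4.1, Lemma 4.5]{GGK25}}]\label{fct:ggk}
Let $A$ and $B$ be conformable Monge matrices with dimensions at most $n+1$ and core sizes at most $\delta$, given in condensed representation.
\begin{enumerate}
\item The matrix $A\otimes B$ is Monge, and its condensed representation can be computed in $\Oh(n+\delta\lambda)$ time.
\item The condensed representation of a contiguous submatrix of $A$ can be computed in $\Oh(n+\delta)$ time.
\item After $\Oh(n+\delta\lambda)$-time preprocessing, any entry of $A$ can be retrieved in $\Oh(\lambda)$ time.
\end{enumerate}
\end{fact}

Finally, we use a standard way of searching in partially defined Monge matrices.

\begin{lemma}\label{lm:search}
Consider a partial matrix with at most $m$ rows and $m$ columns, in which the defined entries of each row form a given interval and every fully defined submatrix is Monge.
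Using $\Oh(m\log(m+1))$ time and entry evaluations, we can partition the defined entries into fully defined submatrices and find all row minima and column minima of each of them.
\end{lemma}
\begin{proof}
Build a segment tree on the columns, and split the interval of each row into $\Oh(\log(m+1))$ canonical intervals.
Each canonical interval, together with the rows that use it, is a fully defined submatrix.
The dimensions of these submatrices sum to $\Oh(m\log(m+1))$.
Apply the SMAWK algorithm~\cite{AKMSW87} to each submatrix and to its transpose.
\end{proof}

\section{The Core of the Cost Matrix}\label{sec:core}

In this section, the weights are integers.
We obtain $C$ by iterating \eqref{eq:rec} a logarithmic number of times.
The usual iterates are the costs of trees of bounded height, but they are inconvenient here: adding one light item to an almost full tree can push heavy items down.
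We start from an additive upper bound on $C$ instead.

Let $H\coloneqq2\lceil\log(W+1)\rceil$ and $\Pi\coloneqq4(\lambda+H)W+1$.
We define matrices $X^0,\ldots,X^H$, indexed by $[0\dd n]^2$, by setting $X^h_{i,j}\coloneqq\Pi\cdot(i-j)$ for $i\ge j$ and
\[
X^0_{i,j}\coloneqq\lambda\sum_{k\in(i\dd j]}w_{k-1,k},
\qquad
X^{h+1}_{i,j}\coloneqq w_{i,j}+\min_{k\in(i\dd j]}\left(X^h_{i,k-1}+X^h_{k,j}\right)
\qquad\text{for }i<j.
\]

\begin{lemma}\label{lm:converge}
For $i\le j$, we have $X^h_{i,j}\ge C_{i,j}$ for every $h$, with equality for $h=H$.
\end{lemma}
\begin{proof}
For $i<j$, we have $X^0_{i,j}\ge\lambda w_{i,j}\ge C_{i,j}$, and \eqref{eq:rec} propagates the inequality to all $h$.
For the converse, expand $X^H_{i,j}$ along an optimal tree on $(i,j)$.
By \cref{lm:halving}, each node at depth $H$ is a leaf or has weight zero, so its entry in $X^0$ is zero.
Hence, $X^H_{i,j}\le C_{i,j}$.
\end{proof}

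\begin{lemma}\label{lm:lipschitz}
For $i<j$ and every $h$, we have $X^h_{i,j}-X^h_{i+1,j}\le(\lambda+h)\,w_{i,i+1}$.
\end{lemma}
\begin{proof}
We use induction on $h$; equality holds for $h=0$.
If $j=i+1$, then $X^{h+1}_{i,j}-X^{h+1}_{i+1,j}=w_{i,i+1}$.
Otherwise, let $k\in(i+1\dd j]$ attain the minimum for $X^{h+1}_{i+1,j}$.
Using the same $k$ for $X^{h+1}_{i,j}$ gives
\[
X^{h+1}_{i,j}-X^{h+1}_{i+1,j}\le q_i+p_{i+1}+X^h_{i,k-1}-X^h_{i+1,k-1}\le(\lambda+h+1)\,w_{i,i+1}.\qedhere
\]
\end{proof}

Since $\sum_i w_{i,i+1}\le2W$, all entries above the diagonal lie between $0$ and $2(\lambda+H)W<\Pi/2$.
Let $A^h$ be $X^h$ without its last column, and let $B^h$ be $X^h$ without its first row.
For $i<j$, an index $k\in[1\dd n]\setminus(i\dd j]$ gives $X^h_{i,k-1}+X^h_{k,j}\ge\Pi$.
Therefore,
\begin{equation}\label{eq:product}
X^{h+1}_{i,j}=w_{i,j}+(A^h\otimes B^h)_{i,j}\qquad\text{for }i<j.
\end{equation}

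\begin{lemma}\label{lm:core}
Every matrix $X^h$ is Monge and satisfies $\delta(X^h)\le n+2(\lambda+H)W$.
\end{lemma}
\begin{proof}
The density of $X^h$ at $(i,j)$ is zero for $j<i$, and it is $X^h_{i,i+1}+\Pi>0$ for $j=i$.
For $j>i$, the density of $X^0$ is zero, so $X^0$ is Monge.
Suppose that $X^h$ is Monge.
The density of $X^{h+1}$ at $(i,i+1)$ is
\begin{equation}\label{eq:superdiag}
X^{h+1}_{i,i+2}-w_{i,i+1}-w_{i+1,i+2}=\min\{X^h_{i,i+1},X^h_{i+1,i+2}\}-q_{i+1},
\end{equation}
which is non-negative because $X^h_{a,a+1}\ge w_{a,a+1}$ for all $a$.
For $j\ge i+2$, equation \eqref{eq:product} applies to all four entries involved, and the terms from $w$ cancel.
The density of $X^{h+1}$ at $(i,j)$ thus equals that of the Monge matrix $A^h\otimes B^h$.

The densities of $X^h$ in row $i$ to the right of the diagonal sum to $X^h_{i,n}-X^h_{i+1,n}-X^h_{i,i+1}$, which is at most $(\lambda+H)w_{i,i+1}$ by \cref{lm:lipschitz}.
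They are non-negative integers, so at most $2(\lambda+H)W$ of them are non-zero over all rows.
The diagonal contributes $n$ further core elements.
\end{proof}

\begin{proposition}\label{prp:linear}
For integer weights, in $\Oh(\min\{n^2,n+W\}\log^3(n+W+1))$ time we can build an oracle that returns any value $C_{i,j}$ in $\Oh(\lambda)$ time.
\end{proposition}
\begin{proof}
The condensed representation of $X^0$ takes $\Oh(n)$ time to write down.
Given that of $X^h$, we compute that of $A^h\otimes B^h$ using \cref{fct:ggk}.
We keep its core elements $(i,j)$ with $j\ge i+2$, and we add the densities at $(i,i)$ and $(i,i+1)$ from the proof of \cref{lm:core}.
The right-hand side of \eqref{eq:superdiag} is explicit, since $X^0_{a,a+1}=\lambda w_{a,a+1}$ and $X^h_{a,a+1}=w_{a,a+1}$ for $h\ge1$.
The first row of $X^{h+1}$ follows from \eqref{eq:product}, and its first column is known.
There are $H$ rounds, and all core sizes are bounded both by $n^2$ and by \cref{lm:core}.
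Finally, we preprocess $X^H$ for entry queries, which return the correct values by \cref{lm:converge}.
\end{proof}

\section{Properties of Near-Optimal Trees}\label{sec:slots}

From now on, the weights may be real unless stated otherwise.
To compare different trees, we draw them inside a common infinite binary tree, using the correspondence with dyadic intervals familiar from alphabetic codes~\cite{GM59}.
A \emph{slot} of \emph{depth} $d$ is an interval $[a2^{-d},(a+1)2^{-d}]$ with $a\in[0\dd2^d)$, and its \emph{children} are its two halves.

\begin{definition}
A \emph{layout} of a sequence of consecutive items assigns a slot to each of them.
A gap is \emph{drawn} as the interior of its slot, and a key is drawn as the midpoint of its slot.
We require the drawings to be pairwise disjoint and ordered in the same way as the items.
The cost of a layout is defined as for a tree, using the depths of the slots.
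An item is \emph{inside} a slot $v$ if it is drawn within the interior of $v$.
\end{definition}

The slot of an item inside $v$ is contained in $v$.
Any tree on $(i,j)$ can be \emph{planted} at a slot of depth $d$, by assigning this slot to the root and the children of each slot to the children of its node.
This increases the cost by $d\,w_{i,j}$.
General layouts may leave space unused, but they are never cheaper than trees.

\begin{lemma}\label{lm:layout}
Every layout of all the items has cost at least $\OPT$.
\end{lemma}
\begin{proof}
We show by induction on $j-i$ that, if the range $(i,j)$ is laid out inside a slot $v$ of depth $d$, then some tree on $(i,j)$ puts each item at depth at most the depth of its slot minus $d$.
This is clear for $i=j$.
For $i<j$, we may assume that $v$ is the smallest slot with the whole range inside.
No gap is assigned $v$ itself, so every gap is inside a child of $v$.
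By minimality, gaps $i$ and $j$ are inside different children.
Hence, for some key $k$, the range $(i,k-1)$ is inside the left child and $(k,j)$ is inside the right child.
The slot of $k$ has depth at least $d$, so we can make $k$ the root and apply the induction hypothesis to both children.
\end{proof}

Fix a threshold $\tau>0$.
A slot $v$ is \emph{relevant} for a gap $x$ if there is a layout of all the items, of cost at most $\OPT+\tau/2$, in which the items inside $v$ include $x$ and weigh more than $\tau$ in total.

\begin{lemma}\label{lm:few-slots}
For every gap $x$ and depth $d$, at most $20+10\,\OPT/\tau$ slots of depth $d$ are relevant for $x$.
\end{lemma}
\begin{proof}
Let $\ell\coloneqq2^{-d}$.
List the relevant slots from left to right, and keep every fifth one, starting with the first.
Call the kept slots $v_1,\ldots,v_m$, where $v_a=[t_a,t_a+\ell]$ and $t_{a+1}\ge t_a+5\ell$.
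We may assume $m\ge2$.

Call $x$ and the items before it \emph{left} items, and call the others \emph{right} items.
For each $a$, fix a layout witnessing that $v_a$ is relevant.
Let $L_a$ and $R_a$ be the costs of its left and right items, and let $l_a$ and $r_a$ be the weights of its left and right items inside $v_a$.
Then $L_a+R_a\le\OPT+\tau/2$ and $l_a+r_a>\tau$.
Since $x$ is inside $v_a$, the remaining left items are drawn in $[0,t_a]$, and the remaining right items are drawn in $[t_a+\ell,1]$.

For $a<m$, take the left items from the $a$th layout and the right items from the $(a+1)$th layout.
There is free space between them, which we use as follows.
The interval $[t_a,t_a+3\ell]$ contains a slot of length $2\ell$.
We move the left items inside $v_a$ by the increasing affine map from $v_a$ onto that slot, which decreases their depths by one.
Likewise, we move the right items inside $v_{a+1}$ to a slot of length $2\ell$ in $[t_{a+1}-2\ell,t_{a+1}+\ell]$.
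As $t_a+3\ell\le t_{a+1}-2\ell$, the result is a layout, and \cref{lm:layout} yields
\[
\OPT\le L_a+R_{a+1}-l_a-r_{a+1}.
\]
Summing over $a\in[1\dd m)$, we obtain $(m-1)\OPT\le m(\OPT+\tau/2)-(m-2)\tau$.
Thus, $m\le4+2\,\OPT/\tau$.
\end{proof}

\section{Optimal Binary Search Tree Algorithm}\label{sec:algorithm}

We first turn \cref{prp:linear} into an approximate oracle for arbitrary weights.

\begin{lemma}\label{lm:approx}
Given $\eps$ with $W/n^{\Oh(1)}\le\eps\le W$, in $\tOh(nW/\eps)$ time we can build an $\tOh(1)$-time oracle for values $\widehat C_{i,j}\in[C_{i,j},\,C_{i,j}+\eps]$ that satisfy the inequalities of \cref{fct:ky}.
\end{lemma}
\begin{proof}
Round all weights down to multiples of $\eta\coloneqq\eps/(cn\lambda)$, where $c$ is a large constant.
Let $C'\le C$ be the cost matrix for the rounded weights.
In units of $\eta$, these weights are integers with sum at most $cn\lambda W/\eps$, so \cref{prp:linear} gives an oracle for $C'$ in the claimed time.
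By \cref{lm:halving}, every range has a tree of height $\Oh(\lambda+\log c)$ that is optimal for the rounded weights; here, subtrees of weight zero are taken to be balanced.
Undoing the rounding increases its cost by at most $(2n+1)\eta\cdot\Oh(\lambda+\log c)\le\eps$.
Hence, we can set $\widehat C_{i,j}\coloneqq C'_{i,j}+\eps$.
\end{proof}

Call a range $(i,j)$ \emph{heavy} if $i<j$ and $w_{i,j}>\tau$, and \emph{light} otherwise.
Subranges of light ranges are light.
A node of a tree is heavy or light according to its range.

\begin{proposition}\label{prp:top}
Let $\tau\in[W/n,W]$.
Given an oracle for $C_{i,j}$ on light ranges, an optimal tree can be constructed using $\tOh(nW/\tau)$ time and oracle calls.
\end{proposition}
\begin{proof}
Fix an optimal tree $T$, planted at $[0,1]$.
By \cref{lm:halving}, its heavy nodes have depth less than $D\coloneqq2\lceil\log(W/\tau)\rceil$.
Apply \cref{lm:approx} with $\eps\coloneqq\tau/(2D+2)$, and let $\theta\coloneqq\widehat C_{0,n}+D\eps$, so that
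\[
\OPT+D\eps\le\theta\le\OPT+\tau/2.
\]
Write $C^d_{i,j}\coloneqq C_{i,j}+d\,w_{i,j}$ and $\widehat C^d_{i,j}\coloneqq\widehat C_{i,j}+d\,w_{i,j}$.
If $k$ is the root of an optimal tree on $(i,j)$, then
\begin{equation}\label{eq:split}
C^d_{i,j}=C^{d+1}_{i,k-1}+(d+1)p_k+C^{d+1}_{k,j}.
\end{equation}

\subparagraph{Phase 1: Finding the slots.}
We visit slots from the top down.
A visited slot $v$ has a sorted set $Y_v\subseteq[0\dd n]$ and two vectors $\alpha_v,\beta_v\colon Y_v\to\mathbb{R}\cup\{\infty\}$.
The vectors estimate the costs of the items to the left and to the right of $v$.
For $v=[0,1]$, we set $Y_v=[0\dd n]$ and $\alpha_v(0)=\beta_v(n)=0$, and all other entries are infinite.

Let $v$ have depth $d$.
A heavy range $(i,j)$ with $i,j\in Y_v$ \emph{passes} at $v$ if $d<D$ and
\[
\alpha_v(i)+\widehat C^d_{i,j}+\beta_v(j)\le\theta.
\]
Let $S_v$ consist of the gaps in $Y_v$ that belong to a passing range.
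If $S_v\ne\emptyset$, we visit the left child $v_0$ and the right child $v_1$ of $v$, with $Y_{v_0}=Y_{v_1}=S_v$.
The vectors $\alpha_{v_0}$ and $\beta_{v_1}$ are the restrictions of $\alpha_v$ and $\beta_v$, and
\begin{align*}
\alpha_{v_1}(k)&\coloneqq\min\{\alpha_v(i)+\widehat C^{d+1}_{i,k-1}+(d+1)p_k : i\in S_v,\ i<k\},\\
\beta_{v_0}(k)&\coloneqq\min\{(d+1)p_{k+1}+\widehat C^{d+1}_{k+1,j}+\beta_v(j) : j\in S_v,\ j>k\}.
\end{align*}
Call a node of $T$ a \emph{top node} if it is the root or its parent is heavy.

\begin{claim}\label{clm:complete}
If a top node has slot $v$ and range $(i,j)$, then $v$ is visited and $[i\dd j]\subseteq Y_v$.
If the node is heavy, then $[i\dd j]\subseteq S_v$.
\end{claim}
\begin{claimproof}
We use induction on the depth $d$ and also show that $\alpha_v(i)+C^d_{i,j}+\beta_v(j)\le\OPT+d\eps$.
This holds at the root.
If the node is heavy, then $d<D$, and replacing $C$ with $\widehat C$ gives a value of at most $\OPT+D\eps\le\theta$.
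Hence, $(i,j)$ passes.
By \eqref{eq:split}, the inequality holds for both children with one more $\eps$.
\end{claimproof}

\begin{claim}\label{clm:size}
The sets $Y_v$ of all visited slots have total size $\tOh(nW/\tau)$.
\end{claim}
\begin{claimproof}
Let $v=[t,t']$.
If $\alpha_v(i)$ is finite, then the items before gap $i$ have a layout of cost at most $\alpha_v(i)$ drawn in $[0,t]$.
This follows by induction: for $\alpha_{v_1}(k)$, plant an optimal tree on $(i,k-1)$ at $v_0$, and assign $v$ to key $k$.
Symmetrically, if $\beta_v(j)$ is finite, then the items after gap $j$ have a layout of cost at most $\beta_v(j)$ drawn in $[t',1]$.

For a passing range $(i,j)$, combine these two layouts with an optimal tree on $(i,j)$ planted at $v$.
The result costs at most $\theta\le\OPT+\tau/2$, so $v$ is relevant for every gap in $S_v$.
\Cref{lm:few-slots} and $\OPT\le\lambda W$ give $\sum_v|S_v|\le(n+1)D(20+10\lambda W/\tau)$.
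Finally, $\sum_v|Y_v|=n+1+2\sum_v|S_v|$.
\end{claimproof}

A visit to $v$ takes $\tOh(|Y_v|)$ time.
Indeed, after discarding the indices with infinite values, each of the three expressions above is a partial matrix as in \cref{lm:search}, because it differs from a part of $\widehat C$ only by row and column terms.
This directly gives $\alpha_{v_1}$ and $\beta_{v_0}$.
To compute $S_v$, consider one of the fully defined submatrices $I\times J$ of heavy ranges.
Since $\max I<\min J$, all its ranges share a gap.
The union of its passing ranges is thus empty or a single interval, from the first row with minimum at most $\theta$ to the last column with minimum at most $\theta$.
We sort these intervals and intersect their union with $Y_v$.

\subparagraph{Phase 2: The exact sweep.}
For a visited slot $v$ of depth $d$ and a vector $f$ on $Y_v$, the procedure $\mathtt{Sweep}(v,f)$ returns a vector $g$ on $Y_v$ computed as follows.
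\begin{enumerate}
\item Set $g(j)\coloneqq\min\{f(i)+C^d_{i,j}: i\in Y_v,\ (i,j)\text{ is a light range}\}$ for all $j\in Y_v$. If $S_v=\emptyset$, return $g$.
\item Compute $g_0\coloneqq\mathtt{Sweep}(v_0,f|_{S_v})$.
\item For $k\in S_v$, set $f_1(k)\coloneqq g_0(k-1)+(d+1)p_k$ if $k-1\in S_v$, and $f_1(k)\coloneqq\infty$ otherwise.
\item Compute $g_1\coloneqq\mathtt{Sweep}(v_1,f_1)$. Replace $g(j)$ with $\min\{g(j),g_1(j)\}$ for $j\in S_v$, and return $g$.
\end{enumerate}
By induction from the bottom, every finite $g(j)$ equals $f(i)$ plus the cost of some tree on $(i,j)$ planted at $v$, for some $i$.
Conversely, if a top node has slot $v$ and range $(i,j)$, then $g(j)\le f(i)+C^d_{i,j}$.
For a light node, this is due to Step 1 and \cref{clm:complete}.
For a heavy node, it follows from \cref{clm:complete}, equation \eqref{eq:split}, and the same inequality for both children.

We call $\mathtt{Sweep}$ on $[0,1]$, with $f(0)=0$ and all other entries infinite, and obtain $g(n)=\OPT$.
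Each visited slot receives exactly one call, which takes $\tOh(|Y_v|)$ time and oracle calls by \cref{fct:ky,lm:search}.
\Cref{clm:size} therefore bounds both phases.
By storing the minimizers, we trace back an optimal tree up to subtrees on disjoint light ranges, and \cref{obs:traceback} supplies those.
\end{proof}

It remains to provide the oracle for light ranges.

\thmmain*
\begin{proof}
If $W>n^3$, we use Knuth's algorithm, so assume $W\le n^3$.
\Cref{prp:linear,obs:traceback} give the bound $\tOh(n+W)$.
For the other bound, let $\tau\coloneqq\lceil W^{2/3}\rceil$.

Partition the gaps greedily, from left to right, into maximal \emph{blocks} $[a\dd b]$ such that $(a,b)$ is light.
For each block, let $e$ be the largest index such that $(b,e)$ is light, and call $(a,e)$ a \emph{window}.
Every light range that starts in $[a\dd b]$ is contained in this window.
A window with at least two gaps has weight at most $2\tau$.
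As the next block is maximal, the window does not extend beyond it, so each gap lies in at most two windows.

Apply \cref{prp:linear} to every window with at least two gaps.
For a window with $m$ gaps, this takes $\tOh(\min\{m^2,m+\tau\})\subseteq\tOh(m\sqrt{\tau})$ time.
We obtain an $\tOh(1)$-time oracle for light ranges in $\tOh(n\sqrt{\tau})$ time.
With \cref{prp:top}, the total time is $\tOh(n\sqrt{\tau}+nW/\tau)=\tOh(nW^{1/3})$.
\end{proof}

\thmreal*
\begin{proof}
If $\Phi>n^2$, we use Knuth's algorithm.
Otherwise, let $\tau\coloneqq W/\lceil\sqrt{\Phi}\rceil$.
A light range with $i<j$ satisfies $(j-i)W/\Phi\le\sum_{k\in(i\dd j]}w_{k-1,k}\le2\tau$, so $j-i\le2\sqrt{\Phi}$.
We tabulate the costs of these ranges in $\Oh(n\sqrt{\Phi})$ time using \cref{fct:ky}, and then apply \cref{prp:top}.
\end{proof}

\section{Lower Bound: Sketch}\label{sec:lower-sketch}

The leaves of a tree partition the root slot into \emph{tiles}.
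With suitable gap weights, each tile is either \emph{rigid}, with one admissible length, or \emph{flexible}, in which case it can double its length at a prescribed \emph{price}.
A run of flexible tiles behaves like a spring: to reach a given length, it extends the tiles whose price is below some threshold, which we call the \emph{tension}.
Key weights reward tile boundaries that fall on multiples of large powers of two.
This lets a run of rigid tiles read its own position.

The central part of our instance alternates about $m$ springs and readers, each with about $s$ tiles, where $m\le s$.
At tension proportional to $u$, the $c$th reader sees the value $z+cu$, where the offset $z$ is free.
Small deviations from this line simulate the evaluation of a formula.
There are about $s$ values of $u$, about $s$ values of $z$, and about $m$ copies of the formula along the line.
Hence, $n\approx ms$ keys test $ms^2$ assignments.

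The main obstacle is that springs have convex cost, so normally only one tension is optimal.
We cancel this cost exactly using a \emph{selector}, whose cost is concave in its length.
A single reader could do so, but it would need too much weight.
Instead, the selector chooses $u$ one digit at a time, with tiles of geometrically decreasing sizes.
A tile needs weight about $s$ per unit of length to support $s$ different prices, and the total length is about $s^2$.
Thus, $W\approx s^3$ and $\Phi\approx s^2$, and the number of assignments is about $nW^{1/3}\approx n\sqrt{\Phi}$.

\appendix

\section{Lower Bound: Formal Proofs}\label{app:lower}

Formulas consist of binary AND and OR gates, with literals at the leaves.
We derive \cref{thm:lower} from the following reduction.

\begin{proposition}\label{prp:reduction}
Fix a rational $\mu\in[\frac13,\frac12]$.
Given a formula $\varphi$ with $N$ variables and size $2^{o(N)}$, in $2^{(1-\mu)N+o(N)}$ time we can construct an instance with non-negative integer weights and
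\[
n=2^{(1-\mu)N\pm o(N)},\qquad W\le2^{3\mu N+o(N)},\qquad\Phi\le2^{2\mu N+o(N)},
\]
along with a number that equals $\OPT$ if and only if $\varphi$ is satisfiable.
\end{proposition}

\thmlower*
\begin{proof}
In the first case, let $e\coloneqq\min\{\gamma,1+\gamma/3,2\}>1$, and let $\mu$ be the point of $[\frac13,\frac12]$ closest to $\gamma/(3+\gamma)$.
Then $1-\mu\le1/e$ and $3\mu\le\gamma/e$.
To the instance of \cref{prp:reduction}, append a key of weight $W+1$ and then items of weight zero.
By a rotation argument, the new key is the root of every optimal tree, so the optimum grows by exactly $2W+1$.
We can pad in this way to $n'=2^{N/e+o(N)}$ keys with $2W+1\le(n')^{\gamma}$.
The assumed algorithm then takes $2^{(1-\eps/e)N+o(N)}$ time.

In the second case, we may assume $\gamma\le2$.
Choose $\mu\ge\frac13$ slightly below $\gamma/(2+\gamma)$, so that $2\mu<\gamma(1-\mu)$ and $(1-\mu)(1+\gamma/2-\eps)<1$.
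For large $N$, the instance satisfies $\Phi\le n^{\gamma}$, and the algorithm takes $2^{(1-\Omega(1))N}$ time.
\end{proof}

The rest of this appendix proves \cref{prp:reduction}.
We assume that $N$ is large and set
\[
N_1\coloneqq\lceil\mu N\rceil,\quad N_2\coloneqq\max\{0,N-2N_1\}\le N_1,\quad h\coloneqq\lceil\sqrt{N_1}\rceil,\quad b\coloneqq2^{h+1},\quad s\coloneqq2(4b)^h.
\]
After adding dummy variables, $\varphi$ has $2N_1+N_2$ variables.
Note that $b=2^{o(N)}$ and $s=2^{N_1+o(N)}$.
Let $G$ be the power of two in $[8N,16N)$.
Let $U$ consist of the integers in $[0\dd b^h)$ whose base-$b$ digits are all smaller than $b/G$.

\subsection{From Formulas to Mazes}

\begin{definition}
A \emph{maze} with \emph{lanes} $[0\dd L]$, \emph{layers} $[0\dd m]$, and modulus $M$ is a sequence of sets $\Gamma_0,\ldots,\Gamma_m\subseteq[0\dd L]\times[0\dd M)$.
On input $(u,z)\in\mathbb{Z}^2$, the \emph{value} of layer $c$ is $v_c\coloneqq(z+cu)\bmod M$, and lane $a$ is \emph{open} in this layer if $(a,v_c)\in\Gamma_c$.
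The maze \emph{accepts} $(u,z)$ if there is a \emph{walk} $a_0,\ldots,a_m$, with $a_c$ open in layer $c$ and $|a_c-a_{c-1}|\le1$.
\end{definition}

The next proof encodes assignments by Chinese remaindering, a familiar device in fine-grained reductions; see, e.g.,~\cite{Wil18}.

\begin{lemma}\label{lm:maze}
In $2^{N_1+N_2+o(N)}$ time, we can construct a maze with $2\le L\le2^{o(N)}$, $m=2^{N_2+o(N)}$, and $M=2^{N_1+o(N)}$, where $M\ge\max\{m,s\}$ is a power of two, such that:
\begin{enumerate}
\item if $\varphi$ is satisfiable, then the maze accepts some $(u,z)$ with $u\in U$;
\item if the maze accepts some $(u,z)$ with $|u|\le s$, then $\varphi$ is satisfiable.
\end{enumerate}
\end{lemma}
\begin{proof}
We first implement monotone formulas over \emph{atoms}, each of which tests a predicate on the value of its own layer.
A \emph{block} of width $L'\ge2$ is a sequence of layers on lanes $[0\dd L']$ in which lanes $0$ and $L'$ are always open, and no other lane is open in the first or last layer.
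It \emph{implements} a formula if a walk can enter in lane $0$ and leave in lane $L'$ exactly when the formula is true.
\begin{itemize}
\item An atom has width $2$ and three layers. Lane $1$ is open in the middle layer if and only if the predicate holds there.
\item For the AND of blocks of widths $L_1$ and $L_2$, put the first block on lanes $[0\dd L_1]$, followed by the second one on lanes $[L_1\dd L_1+L_2]$. Add one layer at each end. Open lanes $0$ and $L_1+L_2$ throughout, and close everything else outside the two blocks.
\item For the OR of blocks, concatenate them after equalizing their widths by ANDs with constantly true atoms.
\end{itemize}
A formula with $S$ atoms gets width at most $2S$ and $\Oh(S^2)$ layers.

Choose distinct primes $P_1,\ldots,P_h\in(2^h,b)$.
For an integer $x$, concatenate the $h$ lowest bits of each residue $x\bmod P_i$, and let $\bits(x)$ be the first $N_1$ bits of the result.
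On any $b^h$ consecutive integers, $\bits$ takes all values in $\{0,1\}^{N_1}$.
Let $U'$ consist of the $G^h=2^{o(N)}$ integers in $[0\dd b^h)$ whose digits are multiples of $b/G$, so that $U+U'=[0\dd b^h)$.

For each $u'\in U'$ and $\xi\in\{0,1\}^{N_2}$, we build a block for the AND of a \emph{guard} and a modified copy of $\varphi$.
The guard is an atom, in some layer $c_0$, that tests whether $z'\coloneqq v_{c_0}$ lies in $[M/4\dd M/2)$.
The copy is meant to evaluate $\varphi(\bits(u+u'),\bits(z'),\xi)$.
Literals of the last $N_2$ variables become constant atoms.
Any other literal is a function of $(u\bmod P,\,z'\bmod P)$ for one of the primes $P$.
We replace it with an OR, over the residue pairs $(\bar u,\bar z)$ that make it true, of an AND of two atoms.
Each of the two atoms, in its own layer $c$, tests whether $v_c\equiv\bar z+(c-c_0)\bar u\pmod P$.

Every such block has width $2^{o(N)}$ and at most $m_0=2^{o(N)}$ layers, regardless of $M$.
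The maze is the OR of all these blocks, preceded by a layer with only lane $0$ open and followed by a layer with only lane $L$ open.
Let $M$ be the least power of two that is at least $\max\{m,4m_0s\}$.

Suppose that $|u|\le s$ and that the guard of some block holds.
Then $v_c=z'+(c-c_0)u$ throughout the block, without reduction modulo $M$.
The two atoms for $(\bar u,\bar z)$ are three layers apart and $P>3$, so both hold exactly when $u\equiv\bar u$ and $z'\equiv\bar z$ modulo $P$.
Hence, the block evaluates $\varphi$ as intended, which proves the second property.
For the first one, obtain the first and last parts of a satisfying assignment by choosing $u\in U$, $u'$, and $\xi$.
Then choose $z$ so that $z'$ passes the guard and encodes the middle part; this is possible because $M/4\ge b^h$.
\end{proof}

\subsection{Trees as Tilings}

We rescale the root slot to $[0,Q]$, where $Q$ is a power of two.
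Trees then correspond to \emph{tilings}: partitions of $[0,Q]$ into $n+1$ \emph{tiles}, one per gap, where each length $\ell_j$ is a (possibly fractional) power of two and the endpoints of the tile are multiples of $\ell_j$.
Let $t_k$ be the common endpoint of tiles $k-1$ and $k$.
Key $k$ has depth $\log Q-1-\nu(t_k)$, where $\nu$ is the $2$-adic valuation.
Since $\sum_j\ell_j=Q$, for any fixed $\Lambda$ the cost differs by a constant from the \emph{energy}
\[
\sum_j\left(\Lambda\ell_j-q_j\log\ell_j\right)-\sum_kp_k\,\nu(t_k).
\]
Here and below, a \emph{constant} is an explicit quantity that does not depend on the tiling.

We allow key weights equal to $-1$.
They are removed at the end by adding $1$ to every key weight and subtracting $1$ from every gap weight.
This decreases the cost of every tree by $n$, because the depths of the leaves sum to $2n$ more than the depths of the internal nodes.

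We use two building blocks, each with a \emph{unit} $\sigma\ge1$ that is a power of two.
\begin{itemize}
\item A \emph{rigid tile} has weight $\frac34\Lambda\sigma$. Its only \emph{regular} length is $\sigma$.
\item A \emph{link} of \emph{price} $\theta$, where $|\theta|\le\Lambda/8$, is a pair of consecutive tiles of weight $(\Lambda-\theta)\sigma/2$ each. Each has two regular lengths: $\sigma/2$ (\emph{short}) and $\sigma$ (\emph{long}).
\end{itemize}
Making a short tile long adds $\theta$ to the energy per unit of added length.
A link is long if both its tiles are long, and a tiling is \emph{regular} if all its tiles have regular lengths.

\begin{lemma}\label{lm:tile}
Let $|\pi|\le\Lambda/8$.
For a tile of weight $q$ and unit $\sigma$, consider the \emph{$\pi$-reduced energy} $\rho(\ell)\coloneqq(\Lambda-\pi)\ell-q\log\ell$ on powers of two.
Every irregular length exceeds the minimum of $\rho$ by at least $\Lambda\sigma/8$.
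A tile of price $\theta$ attains the minimum when long if $\theta\le\pi$, and when short if $\theta\ge\pi$.
\end{lemma}
\begin{proof}
The increment $\rho(2\ell)-\rho(\ell)=(\Lambda-\pi)\ell-q$ increases with $\ell$.
For a rigid tile, it is at most $-\frac{3}{16}\Lambda\sigma$ at $\ell=\sigma/2$ and at least $\frac18\Lambda\sigma$ at $\ell=\sigma$.
For a tile of a link, it is at most $-\frac{5}{32}\Lambda\sigma$ at $\ell=\sigma/4$, equal to $(\theta-\pi)\sigma/2$ at $\ell=\sigma/2$, and at least $\frac{5}{16}\Lambda\sigma$ at $\ell=\sigma$.
\end{proof}

The next lemma describes the readers.

\begin{lemma}\label{lm:reader}
Consider a run of tiles of length $\sigma$ starting at position $\sigma Y$, and let $\omega_i$ be the weight of the key after its $i$th tile.
Let $B$ be a power of two.
Suppose that $\omega$ vanishes outside an interval $I$ of $2B$ indices, and that $\omega_i+\omega_{i+B}$ is the same for all pairs $i,i+B\in I$.
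Then these keys contribute to the energy a constant minus
\[
\omega_{i^*}\cdot\left(\nu(Y+i^*)-\log B\right),
\]
where $i^*\in I$ is the unique index such that $2B$ divides $Y+i^*$.
\end{lemma}
\begin{proof}
The $i$th key has valuation $\log\sigma+\nu(Y+i)$.
As $Y$ is an integer, the pairs $\{Y+i,Y+i+B\}$ cover each residue modulo $B$ exactly once.
For a non-zero residue, both members have the valuation of that residue.
For the zero residue, one member is $Y+i^*$, and the other has valuation $\log B$.
\end{proof}

\subsection{The Instance}

Let $R$ be the least power of two larger than $L$, and set
\[
r\coloneqq8RM,\qquad g\coloneqq4r,\qquad\Lambda\coloneqq64N^2rb^3,\qquad\Delta\coloneqq2r-4m(R-1).
\]
Note that $8mR\le r$ and $\frac32r\le\Delta\le2r$.
The instance has four parts, listed from left to right.
All keys not mentioned have weight zero.

\subparagraph{Selector.}
This part has stages $j=1,\ldots,h$, with parameters
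\[
\sigma_j\coloneqq g(2b)^{h-j},\qquad\beta_j\coloneqq Rb^{h-j}\sigma_j,\qquad m_j\coloneqq(4b)^j,\qquad F_j\coloneqq2\beta_j(b/G)^2.
\]
Stage $j$ starts with links of unit $\sigma_j$ and prices $(2i-1)Rb^{h-j}$, for $i\in(-m_j\dd m_j]$.
They are followed by $b$ rigid tiles of unit $\sigma_j$.
For each $d\in[-b/8\dd b/8)$, the key after rigid tile number $b/2-d$ has weight $\psi_j(d)\coloneqq\min\{2\beta_jd^2,F_j\}$, and the key after rigid tile number $b/4-d$ has weight $F_j-\psi_j(d)$.

\subparagraph{Left buffer.}
For each unit $r/2,r/4,\ldots,1$, in this order, there are links of prices $2Ri$ for $i\in[-s\dd s]$.

\subparagraph{Maze.}
A \emph{spring} consists of links of unit $1$ and prices $2i$, for $i\in[-Rs\dd Rs]$.
Call a set $A\subseteq\mathbb{Z}_r$ a \emph{half} if it contains exactly one of $y$ and $y+r/2$ for every $y$.
A \emph{check} for a half $A$ consists of $r$ rigid tiles of unit $1$, where the key after the $i$th tile has weight $-1$ if $-i\notin A$.

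Let $\kappa\coloneqq2r+24Rs+12$.
For each layer $c$ of the maze from \cref{lm:maze}, define
\[
A_c\coloneqq\{c\kappa+8Rv+3a+\lfloor2v/M\rfloor:(a,v)\in\Gamma_c\}\subseteq\mathbb{Z}_r.
\]
Adding $r/2$ changes the top bit $\lfloor 2v/M\rfloor$ of $v$ but not the residue modulo $8R$, which also records this bit.
Hence, $A_c$ is disjoint from $A_c+r/2$.
It follows that $A_c$ is the intersection of two halves: let them contain $A_c$ and make opposite choices on the pairs that $A_c$ misses.
Layer $c$ is represented by the checks for these two halves, and consecutive layers are separated by eight springs.

\subparagraph{Right buffer.}
Take the units $1,1,2,4,\ldots,r$, together with the powers of two in the binary expansion of $r+1-8mR$.
For each of them, there are links of prices $2Ri$ for $i\in[-s\dd s]$.
Thus, for each price, the units of the links in the two buffers sum to $g-8mR$.

Let $Q_0\coloneqq\sum_j(3m_j+b)\sigma_j$, and let $Q_1$ be the total length of the tiles listed after the selector when they are regular and none is long.
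Let $Q$ be the least power of two that is at least $Q_0+Q_1+gs+\Delta$.
We add rigid tiles whose units form the binary expansion of the difference.
The links and rigid tiles of the right buffer are arranged by non-decreasing unit.

\subparagraph{Size.}
All prices are at most $2Rs\le\Lambda/8$ in absolute value.
All weights are integers, and every gap has weight at least $\frac7{16}\Lambda$.
The key weights in stages $j,\ldots,h$ sum to at most $2\beta_jb^3\le rb^3\sigma_j$.
In the checks, $(m+1)r\le r\sigma_h$ keys have weight $-1$.
We have $n=\Theta(mr+s\log r)=2^{N_1+N_2+o(N)}$ and $Q=\Oh(gs+mr)=2^{2N_1+o(N)}$.
Consequently, $W=\Oh(\Lambda Q)=2^{3N_1+o(N)}$ and $\Phi=\Oh(Q)$, as required.

By \cref{lm:halving}, applied after the shift of the weights, optimal trees have height $\Oh(N)$.
Therefore, $|\nu(t_k)|\le N^2$ holds in every optimal tiling, as it does in every regular tiling.
In such tilings, \cref{lm:reader} shows that a check for $A$ whose tiles are regular contributes a constant plus a \emph{penalty}.
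The penalty is zero if the check starts at a position in $A$ modulo $r$, and it lies in $[1\dd N^2]$ otherwise.

\subsection{Analysis}

We start by computing the energy of a regular tiling.

\subparagraph{The selector.}
The links of stage $j$ begin and end at multiples of $\sigma_j$, so their total length is $(3m_j+x_j)\sigma_j$ for some $x_j\in[-m_j\dd m_j]$.
Up to a constant, their energy is at least $\beta_jx_j^2$, with equality when the $m_j+x_j$ cheapest links are long.
Define $y_0\coloneqq0$ and
\[
y_j\coloneqq2by_{j-1}+x_j,\qquad d_j\coloneqq y_j-by_{j-1},\qquad u\coloneqq-y_h.
\]
By induction, $|y_j|\le2m_j$, so $|u|\le s$.
The selector has length $Q_0-gu$.
We have $x_j^2=2d_j^2-y_j^2+2b^2y_{j-1}^2$ and $\beta_{j-1}=2b^2\beta_j$, so the following sum telescopes:
\begin{equation}\label{eq:telescope}
\sum_{j=1}^h\beta_jx_j^2=\sum_{j=1}^h2\beta_jd_j^2-Rg\,u^2.
\end{equation}

The rigid tiles of stage $j$ start at $\sigma_jY$ with $Y\equiv y_j\equiv d_j\pmod b$.
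By \cref{lm:reader} with $B=b/4$, their keys contribute a constant minus a \emph{reward} between $0$ and $N^2F_j$.
If $d_j\in[-b/8\dd b/8)$, then $i^*=b/2-d_j$, and the reward is exactly $\psi_j(d_j)$.
Otherwise, $2\beta_jd_j^2\ge2\beta_j(b/8)^2\ge N^2F_j$.
Therefore, the reward never exceeds $2\beta_jd_j^2$, and it equals this value whenever $|d_j|\le b/G$.

\subparagraph{After the selector.}
By the choice of $Q$, the long tiles after the selector add exactly $g(u+s)+\Delta$ to the length.
There, the units of the links of price below $2Ru$ sum to
\[
(g-8mR)(u+s)+8m\cdot R(u+s)=g(u+s).
\]
Call the tiling \emph{balanced} if, after the selector, all tiles of price below $2Ru$ are long and all tiles of price above $2Ru$ are short.
Up to a constant, the energy of the links after the selector is at least
\[
E(u)\coloneqq2Ru\Delta+\sum_{\text{these links with }\theta<2Ru}\sigma\theta,
\]
with equality exactly for balanced tilings.
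For $u\in[-s\dd s)$, we have
\[
E(u+1)-E(u)=2R\Delta+(g-8mR)\cdot2Ru+8m\left(2R^2u+R(R-1)\right)=Rg(2u+1).
\]
Hence, $E(u)=E(0)+Rg\,u^2$, which cancels the last term of \eqref{eq:telescope}.
We have proved the following.

\begin{lemma}\label{lm:energy}
There is a constant $E^*$ such that every regular tiling has energy at least $E^*$.
Equality requires that the tiling is balanced and that all penalties are zero.
These conditions are sufficient if, in every stage $j$, the long tiles form the cheapest links and $|d_j|\le b/G$.
\end{lemma}

Balanced tilings are easy to construct.
Choose any $x_j\in[-m_j\dd m_j]$, and make the $m_j+x_j$ cheapest links of stage $j$ long.
After the selector, make long all links of price below $2Ru$, as well as any set of links of price $2Ru$ whose units sum to $\Delta$.
Such a set exists because the right buffer alone can supply any sum in $[0\dd2r]$.
Leave the other links short.
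The lengths sum to $Q$.
The tiles are aligned because the units do not increase from $0$ up to the right buffer, nor from $Q$ leftwards through the right buffer.
We call the resulting tilings \emph{standard}.

\begin{lemma}\label{lm:regular}
Every optimal tiling is regular.
\end{lemma}
\begin{proof}
Suppose that an optimal tiling $T$ has an irregular tile.
We construct a tiling $T'$ of smaller energy.

First, assume that the leftmost irregular tile is in stage $j$ of the selector.
Let $T'$ agree with $T$ on the earlier stages and continue as a standard tiling with $x_i=-by_{i-1}$ for $i\ge j$.
This is allowed because $b|y_{i-1}|\le m_i$.
Then $y_i=by_{i-1}$ and $u=b^{h-i}x_i$ for $i\ge j$.
Thus, the long links of these stages are exactly those of price below $\pi\coloneqq2Ru$.
By \cref{lm:tile}, every tile of $T'$ from stage $j$ onwards minimizes its $\pi$-reduced energy.
These tiles have the same total length in $T$ and $T'$, so their energy in $T$ is larger by at least $\Lambda\sigma_j/8=8N^2rb^3\sigma_j$.
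The keys from stage $j$ onwards have total absolute weight at most $2rb^3\sigma_j$, so their contributions differ by at most $4N^2rb^3\sigma_j$.
Hence, $T'$ has smaller energy.

Next, assume that the selector is regular and that $f\ge1$ later tiles are irregular.
Let $T'$ agree with $T$ on the selector and continue as a standard tiling.
By \cref{lm:tile} with $\pi=2Ru$, the energy of the tiles in $T$ is larger by at least $f\Lambda/8$.
At most $f$ checks contain irregular tiles, and the contribution of the keys of each such check changes by at most $N^2r$.
Each of the at most $2(m+1)\le2r$ other checks changes only its penalty, by at most $N^2$.
The total change is at most $3fN^2r<f\Lambda/8$, so $T'$ again has smaller energy.
\end{proof}

\begin{proof}[Proof of \cref{prp:reduction}]
The instance and the constant $E^*$ can be computed in $2^{N_1+N_2+o(N)}$ time.
By \cref{lm:energy,lm:regular}, it remains to show that some regular tiling has energy $E^*$ if and only if $\varphi$ is satisfiable.

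In a balanced tiling, let $T_c$ be the position where the checks of layer $c$ start.
It is an integer, and both checks start at $T_c$ modulo $r$.
Each spring has $2Rs+1$ links, of which $R(u+s)$ must be long and exactly one has price $2Ru$.
Therefore,
\begin{equation}\label{eq:step}
T_c-T_{c-1}=\kappa+8Ru+e_c\qquad\text{for some }e_c\in[-4\dd4].
\end{equation}

Suppose that the energy is $E^*$.
Then the tiling is balanced and $T_c\in A_c$ for all $c$.
That is, $T_c\equiv c\kappa+8Rv_c+o_c\pmod r$ for some $(a_c,v_c)\in\Gamma_c$, where $o_c\coloneqq3a_c+\lfloor2v_c/M\rfloor$.
By \eqref{eq:step},
\[
8R(v_c-v_{c-1}-u)\equiv e_c-(o_c-o_{c-1})\pmod{8RM}.
\]
The right-hand side has absolute value at most $3L+5<8R$, so it is zero.
Thus, $v_c\equiv v_{c-1}+u\pmod M$ and $|o_c-o_{c-1}|\le4$, which implies $|a_c-a_{c-1}|\le1$.
The maze accepts $(u,v_0)$, and $\varphi$ is satisfiable by \cref{lm:maze}.

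Conversely, suppose that $\varphi$ is satisfiable.
Then the maze accepts some $(u,z)$ with $u\in U$, with values $v_c$ and a walk $a_c$; define $o_c$ as above.
We construct a standard tiling.
Let $-d_1,\ldots,-d_h$ be the base-$b$ digits of $u$, starting from the most significant one.
Set $y_j=by_{j-1}+d_j$ and $x_j=d_j-by_{j-1}$.
Then $y_h=-u$, $|d_j|<b/G$, and $|x_j|\le m_j$.

It remains to choose the long links of price $2Ru$.
In the left buffer, their units can have any sum in $[0\dd r)$, so we can ensure $T_0\equiv8Rv_0+o_0\pmod r$.
In the springs, we choose them so that $e_c=o_c-o_{c-1}\in[-4\dd4]$.
This gives $T_c\in A_c$ for every $c$.
The units chosen so far sum to at most $r+8m\le\Delta$, and the right buffer supplies the rest of $\Delta$.
By \cref{lm:energy}, this tiling has energy $E^*$.
\end{proof}

\end{document}
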